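# Quasiparticles in hot massless scalar field theory: energy and decay rate from the Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the real and imaginary parts of the resummed retarded self-energy give the energy and decay rate of the soft excitations of hot massless $\lambda\phi^4$ theory in $3+1$ dimensions. We use the exact Heisenberg evolution and the exact Gibbs state, with a fixed momentum cutoff, in a joint limit of weak coupling and large volume. No pole, Gaussian factorization or clustering property is assumed. For any fixed number of lifetimes the propagators converge to damped oscillations, and the spectral function converges to a Breit–Wigner peak. The width at rest is $\lambda^2T^2/768\pi m$, as hard thermal loop resummation predicts. We also obtain the limiting energy distribution of a mode to which one quantum has been added.

## 1 Introduction

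This paper concerns the rule by which the energy and decay rate of a quasiparticle are read off the retarded self-energy. Weldon [1] identified the imaginary part with a net decay rate. Arteaga [2] obtained both halves of the rule for relativistic fields in general backgrounds, first from the spectral representation and then by following the state $a_p^\dagger\rho\,a_p$ in time. He found that the energy evolves as

$$E(t)\approx E^{(0)}+E_p(1+n_p)\,e^{-\Gamma_pt}.\tag{1}$$

That derivation presupposes a quasiparticle regime. It also assumes asymptotic fields, a near-on-shell form of the propagators, Gaussian factorization and a pole, and it leaves aside the infrared problems of massless fields. We prove the rule without these assumptions for the plasmon of hot massless $\lambda\phi^4$ theory, whose mass and width are both generated by the medium.

The perturbative answer is well known. Using the resummation of Braaten and Pisarski [3], Parwani [4] computed the damping rate at rest, and Wang and Heinz [5] treated nonzero momentum. Aarts and Smit [6] and Buchmüller and Jakovác [7] showed that classical field theory reproduces it. These calculations do not bound the omitted terms, and their basis has been questioned. Narnhofer, Requardt and Thirring [8] showed that sharp thermal dispersion relations exclude scattering. Weldon [9] found branch points of the self-energy on the real mass shell. Lowdon and Philipsen [10] argue from these facts that expansions around undamped propagators are inconsistent. Drago, Hack and Pinamonti [11] constructed the thermal state of the massless theory, but as a formal power series.

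The closest theorems come from kinetic theory. Lukkarinen and Spohn [12] proved the damping of equilibrium correlations for the classical lattice nonlinear Schrödinger equation. Madsen, Nam, Spohn and Tran [13] have recently done so for lattice fermions. Both results require at least four space dimensions and a sufficiently short kinetic time. Deng and Hani [14] reach long kinetic times for classical waves with rapidly decaying spectra.

Our result holds for a quantum field in three space dimensions and for any number of lifetimes. The massless problem also has three difficulties absent from those works:

1. The bare potential is not convex, and the mass term that stabilizes the state is itself of order $\lambda$.
2. The occupation numbers have a Rayleigh–Jeans tail extending to $\lambda^{-1/2}$ times the mass, so that no power of the cutoff may be lost in any estimate.
3. Along this tail the dispersion relation degenerates into the light cone.

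From Erdős and Yau [15] and from Ref. [12] we take the truncated Duhamel expansion. From Ref. [12] we also take the use of stationarity, the removal of small momentum transfers and the classification of vertices by loop number. Imposing one resonance condition per vertex follows Ref. [14], and raising the truncation order from one time window to the next follows Ref. [16]. Scale-ordered spanning trees are standard in constructive field theory [17]. The main additions are a real-time power counting that is uniform up to the hard scale, and a comparison of the exact evolution with a damped branching expansion.

The rest of this section states the result. Section 2 approximates the Heisenberg evolution of a soft mode. Section 3 deduces the propagators and the spectral function, and Section 4 follows the excited state in real time. Section 5 discusses the scope of the result. The appendices prove the estimates used in Section 2.

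We write $\ell=\ln(1/\lambda)$. Positive constants $C,c$ are independent of $\lambda$ and may change from line to line.

### 1.1 The model and its thermal mass

The field lives in a periodic box of side $L$. It has the modes $\phi_k=L^{-3/2}\int d^3x\,e^{-ik\cdot x}\phi(x)$ with $k$ in the cube $|k_i|\le\Lambda$. The Hamiltonian is

$$H=\int d^3x\Big[\frac{\pi^2+(\nabla\phi)^2+m_0^2\phi^2}{2}+\frac{\lambda\phi^4}{4!}\Big],\qquad m_0^2=-\frac\lambda2\int_{\rm cube}\frac{d^3k}{(2\pi)^3\,2|k|}+o(\lambda).$$

The counterterm cancels the vacuum tadpole, and the $o(\lambda)$ term allows any higher-order tuning. The state is $\rho=e^{-H/T}/\operatorname{Tr}e^{-H/T}$, with expectation $\langle\cdot\rangle$. We fix $T$ and $\Lambda$, in any ratio, and take

$$\lambda\to0,\qquad e^{\ell^2}\le TL\le e^{\ell^3}.\tag{2}$$

The box is thus larger than every power of the mean free path. For given $\lambda$, $H$ is a Schrödinger operator in finitely many variables with a confining polynomial potential. Its evolution preserves Schwartz space, which justifies the operator manipulations below.

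Put $\omega_k=(k^2+m^2)^{1/2}$ and $n_k=(e^{\omega_k/T}-1)^{-1}$. The thermal mass $m>0$ solves

$$m^2=m_0^2+\frac{\lambda}{2L^3}\sum_k\frac{1+2n_k}{2\omega_k}.$$

The right side decreases with $m$, so the solution is unique. The ratio $m^2/\lambda$ tends to a positive constant, which approaches $T^2/24$ for large $\Lambda/T$.

Up to a constant, $H$ is exactly $H_0+\frac{\lambda}{4!}\int{:}\phi^4{:}$. Here $H_0$ is the free Hamiltonian of mass $m$, and Wick ordering refers to its thermal state $\langle\cdot\rangle_0$. The operators $a_k$ are those of $H_0$.

### 1.2 Dispersion relation and statement of the result

Let $g_+(k)=(1+n_k)/2\omega_k$ and $g_-(k)=n_k/2\omega_k$. The resummed sunset self-energy is

$$\Sigma_R(\nu,p)=\frac{\lambda^2}{6}\sum_{\sigma_i=\pm}\int\frac{d^3k_1d^3k_2}{(2\pi)^6}\,\frac{\prod_ig_{\sigma_i}(k_i)-\prod_ig_{-\sigma_i}(k_i)}{\nu-\Omega},\qquad\Omega=\sum_{i=1}^3\sigma_i\omega_i ,$$

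where $k_1+k_2+k_3=p$, all $k_i$ lie in the cube, and $\omega_i=\omega_{k_i}$. Define

$$\mathcal E_p=E_p-\frac i2\Gamma_p=\omega_p+\frac{\Sigma_R(\omega_p+i\lambda^2T,p)}{2\omega_p}.\tag{3}$$

The small imaginary part only regularizes the principal value. Appendix A recovers the known values

$$\Gamma_p\sim\frac{\pi\lambda^2T^2}{16}\int_{\mathbb R^6}\frac{d^3k_1d^3k_2}{(2\pi)^6}\frac{\delta(\omega_p+\omega_1-\omega_2-\omega_3)}{(\omega_1\omega_2\omega_3)^2},\qquad\Gamma_0\sim\frac{\lambda^2T^2}{768\pi m}.\tag{4}$$

The lifetime is therefore of order $\lambda^{-3/2}/T$.

**Theorem.** *Fix any $\tau,p_*<\infty$ and consider modes with $|p|\le p_*m$. In the limit (2) the following hold.*

*(i) Uniformly in $p$ and in $|t|\le\tau/\Gamma_p$, the exact commutator and anticommutator satisfy*

$$G(t,p)=\langle[\phi_p(t),\phi_{-p}]\rangle=-\frac{i}{E_p}\Big[e^{-\Gamma_p|t|/2}\sin E_pt+o(1)\Big],$$

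$$G^{(1)}(t,p)=\langle\{\phi_p(t),\phi_{-p}\}\rangle=\frac{2T}{E_p^2}\Big[e^{-\Gamma_p|t|/2}\cos E_pt+o(1)\Big].$$

*(ii) In the variable $x=(\nu-E_p)/\Gamma_p$, the probability measure $\nu\,G(\nu,p)\,d\nu/\pi$ on $\nu>0$ converges weakly to $dx/[2\pi(x^2+\frac14)]$.*

*(iii) Prepare the state $a_p^\dagger\rho\,a_p/\langle a_pa_p^\dagger\rangle$ and evolve it for a time $t=s/\Gamma_p$, with $s\ge0$ fixed. The distribution of $x=E_pa_p^\dagger a_p/T$ converges weakly to the density*

$$e^{-s}\,xe^{-x}+(1-e^{-s})\,e^{-x},\qquad x\ge0.\tag{5}$$

## 2 Time evolution of a soft mode

### 2.1 Soft units

From now on we measure lengths and times in units of $1/m$, the Hamiltonian in units of $T$, and the field in units of $\sqrt{mT}$. The mass and temperature become one. The coupling and the effective Planck constant become

$$\varepsilon=\lambda T/m,\qquad\hbar=m/T.$$

Both are of order $\lambda^{1/2}$, and the cutoff is of order $1/\varepsilon$. We have $H=H_0+\varepsilon V$ with $V=\frac1{4!}\int{:}\phi^4{:}$, and the lifetime is of order $\varepsilon^{-2}$. The weights $g_\pm$ acquire a factor $\hbar$, so that throughout the cube

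$$g_\pm(k)\le C\omega_k^{-2},\qquad g_+-g_-=\hbar/2\omega_k .\tag{6}$$

Write $\alpha_t(X)=e^{iHt/\hbar}Xe^{-iHt/\hbar}$, and let $\alpha^0_t$ be the free evolution. The norm

$$\|X\|^2=\tfrac12\langle X^\dagger X+XX^\dagger\rangle$$

is invariant under $\alpha_t$. We follow the normalized mode $b=b_p=(\hbar\omega_p)^{1/2}a_p$.

The auxiliary scales are

$$q_0=\varepsilon^{3/4},\qquad M\approx e^{\ell^{1/2}},\qquad\delta_0,\qquad\delta_1=\ell^{-A},\qquad\delta_2=\delta_1e^{-\ell^{1/3}}.$$

Here $M$ is rounded to a power of two. The constant $\delta_0<1$ will be small and the constant $A$ large.

### 2.2 The damped branching expansion

Let $\chi$ be smooth, radial and nonincreasing, equal to one for $|k|\le1$ and zero for $|k|\ge2$. A vertex with incoming momenta $k_1,\dots,k_4$ has three *transfers* $k_1+k_i$. Split $V=V_>+V_<$, where $V_>$ carries the factor

$$\Xi=\prod_{i=2}^4\Big[1-\chi\Big(\frac{k_1+k_i}{q_0}\Big)\Big].$$

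Put $K=(i\varepsilon/\hbar)[V_>,\cdot\,]$ and $K'=(i\varepsilon/\hbar)[V_<,\cdot\,]$.

By Wick's theorem, $K$ contracts between one and four legs of a Wick monomial with a new vertex. Let $B$ be the part with exactly one contraction, multiplied by $\chi(k/M)$ on each of the three new legs. It replaces one leg by three.

Appendix A constructs a smooth complex frequency shift $\zeta_k$ such that, for $|p|\le p_*$,

$$\omega_p+\varepsilon^2\zeta_p=\mathcal E_p+o(\varepsilon^2).\tag{7}$$

Let $S_r$ act on Wick monomials by multiplying each $a_k$ by $e^{-i(\omega_k+\varepsilon^2\zeta_k)r}$ and each $a_k^\dagger$ by the conjugate factor. Define

$$D_j(t)=\int\alpha^0_{r_j}K\cdots K\alpha^0_{r_0},\qquad Y_j(t)=\int S_{r_j}B\cdots BS_{r_0},\qquad W_N(t)=\sum_{j\le N}Y_j(t).$$

The integrals run over $r_i\ge0$ with $r_0+\dots+r_j=t$. Splitting the time interval gives

$$Y_j(t+t')=\sum_{i=0}^jY_i(t')\,Y_{j-i}(t).\tag{8}$$

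A *word* is an operator $P=Y_{j_J}(t_J)\cdots Y_{j_1}(t_1)b$, with $J$ bounded independently of $\lambda$. Its $i$th time window is assigned a *size* $\delta^{(i)}\in\{\delta_0,\delta_1,\delta_2\}$. The sizes are nonincreasing in $i$ and satisfy $\varepsilon^2t_i\le\delta^{(i)}$. The *order* of $P$ is $\sum_ij_i$, and its *weight* is $\operatorname{wt}(P)=\prod_i(\delta^{(i)})^{j_i/2}$.

The following estimates are proved in Appendices C and D. They hold for small $\lambda$, and the exponent $C$ does not depend on $A$.

**Estimate 1.** *A word of order $n\le2\ell$ satisfies $\|P\|\le\ell^{C(n+1)}\operatorname{wt}(P)$. For fixed order, its two-point functions with $b_{\pm p}$ and $b^\dagger_{\pm p}$ differ from their values in $\langle\cdot\rangle_0$ by $o(1)$. Moreover $\|(K+K')b\|\le\varepsilon\ell^C$.*

**Estimate 2.** *If $P$ has order $n\le2\ell^{2/5}$ and $\varepsilon^2h\le\delta_2$, then*

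$$\|\alpha_hP-W_2(h)P\|\le\ell^{C(n+1)}\operatorname{wt}(P)\,\delta_2^{3/2}+M^{-1/4}.$$

**Estimate 3.** *There is a $\delta_0$ with the following property. Let $P_0$ be any word of fixed order with windows of size $\delta_0$. If $\varepsilon^2t,\varepsilon^2t'\le\delta_0$ and $j+j'\le2\ell^{2/5}$, then*

$$\|Y_{j'}(t')Y_j(t)P_0\|\le C_0\,2^{-j-j'}+\varepsilon^{1/10}.$$

*The constant $C_0$ depends on $P_0$ only through its order and its number of windows.*

### 2.3 From short windows to many lifetimes

Since $\alpha_t$ is an isometry, telescoping over $R$ equal steps gives

$$\|\alpha_{Rh}P-W_N(Rh)P\|\le R\max_{0\le s\le(R-1)h}\|\alpha_hW_N(s)P-W_N(s+h)P\|.\tag{9}$$

We use this twice. Choose $A$ so that $\ell^C\delta_1^{1/2}\le1/\ell$.

First let $P$ have order $n\le2\ell^{1/4}$ and let $\varepsilon^2t\le\delta_1$. Take $R=\lceil e^{\ell^{1/3}}\rceil$, $h=t/R$ and $N=N_1=\lfloor\ell^{2/5}\rfloor$. By (8), the difference on the right of (9) is

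$$\sum_{j\le N_1}[\alpha_h-W_2(h)]Y_j(s)P+\sum_{\substack{i\le2,\ j\le N_1\\ i+j>N_1}}Y_i(h)Y_j(s)P-\sum_{\substack{i\ge3\\ i+j\le N_1}}Y_i(h)Y_j(s)P .$$

Estimates 1 and 2 bound its norm by $\ell^{C(n+1)}(\delta_2^{3/2}+\ell^{-N_1})+\ell M^{-1/4}$. Since $R\le1/\delta_2$, we obtain

$$\|\alpha_tP-W_{N_1}(t)P\|\le\delta_2^{1/3}.\tag{10}$$

Next let $P_0$ be as in Estimate 3 and let $\varepsilon^2t\le\delta_0$. Take $R=\lceil\ell^A\rceil$ and $N=N_0=\lfloor\ell^{1/4}\rfloor$ in (9). By (10), replacing $\alpha_h$ with $W_{N_1}(h)$ costs at most $(N_0+1)\delta_2^{1/3}$ per step. By (8), what remains is a sum of words $Y_{j'}(h)Y_j(s)P_0$ with $j+j'>N_0$, which Estimate 3 controls.

Both errors vanish even after multiplication by $R$. Estimate 3 also bounds the terms of $W_{N_0}$ beyond any fixed order $N$. Hence

$$\limsup_{\lambda\to0}\ \sup_{0\le\varepsilon^2t\le\delta_0}\|\alpha_tP_0-W_N(t)P_0\|\le C_0\,2^{-N}.\tag{11}$$

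Finally let $0\le\varepsilon^2t\le\tau'$, with $\tau'$ arbitrary. Divide $t$ into $\lceil\tau'/\delta_0\rceil$ equal windows and apply (11) to each in turn. At every stage there are finitely many words of fixed order, so the next $N$ can be chosen to make the new error as small as we wish. Earlier errors keep their norm.

Thus for every $\eta>0$ there is a finite sum $P_t$ of words, with orders independent of $\lambda$, such that for small $\lambda$

$$\|\alpha_tb-P_t\|\le\eta,\qquad P_t=e^{-i(\omega_p+\varepsilon^2\zeta_p)t}\,b+(\text{Wick monomials of degree}\ge3).\tag{12}$$

The second relation holds because $B$ always raises the degree. All bounds are uniform in $t$ and $p$. Equation (12) is the basis of the next two sections.

## 3 Quasiparticles: propagators and spectral function

In the free thermal state, a Wick monomial of degree three or more is orthogonal to every linear field. Let $X$ be any of $b_{\pm p},b^\dagger_{\pm p}$. Equations (7) and (12) and Estimate 1 give, on letting $\eta\to0$ after $\lambda\to0$,

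$$\langle b(t)X\rangle=e^{-i\mathcal E_pt}\langle bX\rangle_0+o(1),\qquad\langle Xb(t)\rangle=e^{-i\mathcal E_pt}\langle Xb\rangle_0+o(1).\tag{13}$$

Now $\phi_p=(b_p+b_{-p}^\dagger)/\sqrt2\,\omega_p$, and both $\langle b^\dagger b\rangle_0$ and $\langle bb^\dagger\rangle_0$ tend to one. This proves the formula for $G^{(1)}$ when $t\ge0$. Negative times follow from stationarity.

The commutator is smaller by a factor $\hbar$, so it cannot be obtained by subtracting the two relations (13). Let $\mathcal L=i\partial_t\alpha_t|_{t=0}$, which is self-adjoint for our norm. The KMS condition reads

$$\frac1\hbar\langle[X,X']\rangle=\frac12\langle\{\vartheta(\mathcal L)X,X'\}\rangle,\qquad\vartheta(\nu)=\frac2\hbar\tanh\frac{\hbar\nu}2 .$$

By Estimate 1,

$$\|(\mathcal L-\omega_p)b\|\le\varepsilon\ell^C.\tag{14}$$

Since $|\vartheta'|\le1$ and $\vartheta(\omega_p)\to\omega_p$, it follows that $\|\vartheta(\mathcal L)b-\omega_pb\|\to0$. The same holds for $b(t)$, uniformly in $t$. Combining this with (13) gives the formula for $G$ and proves (i).

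By (14), the positive-frequency part of $\phi_p$ equals $b/\sqrt2\,\omega_p$ up to $o(1)$ in norm. By (13), the spectral measure of $b$ in the variable $x$ has a characteristic function tending to $e^{-|s|/2}$ for every real $s$. Lévy's continuity theorem then gives the Breit–Wigner limit. This step needs (13) for arbitrarily many lifetimes.

Passing from $G^{(1)}$ to $\nu G/\hbar$ multiplies the measure by $\nu\vartheta(\nu)/2$, which is asymptotically constant across the peak. The peak then has total mass one and exhausts the canonical sum rule $\int_0^\infty\nu G\,d\nu/\pi\hbar=1$. This proves (ii).

## 4 Quasiparticles: real-time evolution of the excited state

We first derive Gaussian factorization. Expand the expectation of a fixed product of $P_t,P_t^\dagger,b,b^\dagger$ as in Appendix B. By parity, each connected component of a graph contains an even number of these operators.

A component containing four or more carries a factor $L^{-3}$ or smaller. Its real-time vertices are bounded in number and cost at most a fixed power of $1/\varepsilon$. Each Euclidean vertex contributes $\varepsilon\ell^C$, by (C.5). Such components therefore vanish in the limit (2), and Wick's rule holds up to $o(1)$.

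Next we transfer this property to $b(t)$. Put $\Psi=\rho^{1/2}$, and let $\|\cdot\|_2$ and $(\cdot,\cdot)$ be the Hilbert–Schmidt norm and product. In the energy basis,

$$(\sqrt{\rho_i}-\sqrt{\rho_j})^2\le\tfrac14(\rho_i+\rho_j)(E_i-E_j)^2 ,$$

so that $\|X\Psi-\Psi X\|_2\le\hbar\|\mathcal LX\|$. This has two consequences:

- The prepared vector $b^\dagger\Psi$ differs from $\xi=\Psi b^\dagger$ by $o(1)$. It suffices to find the distribution in $\xi$.
- Let $X_i$ be $b(t)$ or $b^\dagger(t)$, and let $Q_i$ be $P_t$ or $P_t^\dagger$ accordingly. Then $\|X_i\Psi-\Psi Q_i\|_2\le2\eta$.

Replacing the factors one at a time, starting from the right, gives

$$(\xi,X_1\cdots X_r\,\xi)=\langle Q_1\cdots Q_r\,b^\dagger b\rangle+O(\eta).$$

Indeed, each error is at most $2\eta\|X\Psi Q\|_2$, where $X$ is a product of operators at time $t$ and $Q$ is a product of $P_t$, $b$ and their adjoints. We have

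$$\|X\Psi Q\|_2^2\le\|X^\dagger X\Psi\|_2\,\|\Psi QQ^\dagger\|_2 .$$

By stationarity and Wick's rule, the upper limit of the right side as $\lambda\to0$ is bounded independently of $\eta$.

The moments in $\xi$ are therefore asymptotically those of two circular complex Gaussian variables $z_0,z_t$ of unit variance, weighted by $|z_0|^2$. By (13), their correlation has squared modulus $e^{-s}$. Hence

$$\big(\xi,[b^\dagger(t)b(t)]^k\xi\big)\longrightarrow\mathbb E\,|z_0|^2|z_t|^{2k}=k!\,(1+ke^{-s}).$$

These are the moments of (5), and they determine it. In the original units $b^\dagger b=\omega_pa_p^\dagger a_p/T$, and $E_p/\omega_p\to1$. This proves (iii).

The limiting distribution has mean energy $T+Te^{-\Gamma_pt}$. Since $E_p(1+n_p)\to T$, the excess is the one in (1). Equation (5) also shows that the whole distribution is a mixture of the initial and thermal distributions, with weights $e^{-\Gamma_pt}$ and $1-e^{-\Gamma_pt}$.

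## 5 Summary and discussion

Soft quasiparticles exist in weakly coupled hot massless $\lambda\phi^4$ theory, and (3) gives their energy and decay rate with an error much smaller than the width. The spectral and real-time descriptions agree. The Lorentzian shape and the Gaussian factorization, which are inputs in Ref. [2], here follow from the Hamiltonian. They hold although the occupation number $n_p\sim T/E_p$ diverges.

The result is compatible with Refs. [8, 9]. It describes the spectral function on the scale of its width, and makes no claim about a pole on a second sheet. It does show that the singularities emphasized in Refs. [9, 10] leave the leading resummed prediction intact.

The theorem has the following limitations. It concerns the thermal state of one model, whereas the formal argument of Ref. [2] covers general backgrounds. The cutoff is arbitrary but fixed, and the volume grows jointly with $1/\lambda$ as in (2). We obtain no rate of convergence, and we do not treat $t\to\infty$ at fixed coupling. Part (iii) asserts convergence in distribution, so (1) is recovered as the mean of the limiting law. Gauge theories are outside the argument.

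## Appendix A. The sunset self-energy

We use two elementary tools. The first is the change of variables to $\omega=\omega_k$ and $\omega'=\omega_{k+a}$. After integrating over the azimuth about $a$,

$$d^3k=\frac{2\pi}{|a|}\,\omega\omega'\,d\omega\,d\omega'.\tag{A.1}$$

For the second, let $u_1,u_2,u_3$ be supported in $|k|\le2\mu$, with derivatives up to a fixed high order bounded by $C\mu^C$. Then, for any value of $k_1+k_2+k_3$,

$$\Big|\int d^3k_1d^3k_2\prod_iu_i(k_i)\,e^{-i\Omega r}\Big|\le C\mu^C(1+|r|)^{-3/2}.\tag{A.2}$$

Indeed, the integral is the Fourier transform of a product of three Klein–Gordon waves. Bound one in $L^\infty$ by the standard dispersive estimate and the other two in $L^2$. The bound survives factors $\Xi$. These are Fourier transforms of measures of bounded total variation, so they only average over translations of the waves.

In soft units define

$$F(r,k)=\frac16\sum_\sigma\int\frac{d^3k_1d^3k_2}{(2\pi)^6}\prod_ig_{\sigma_i}(k_i)\,\frac{1-e^{-\hbar\Omega}}{\hbar\Omega}\,e^{-i\Omega r},\qquad k_1+k_2+k_3=k.$$

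The weight is positive and at most $C(\omega_1\omega_2\omega_3)^{-2}$. Since $\prod g_{-\sigma_i}=e^{-\hbar\Omega}\prod g_{\sigma_i}$, the self-energy splits into static and dynamic parts, as in Ref. [6]:

$$\varepsilon^{-2}\Sigma_R(\nu,k)=-F(0,k)-i\nu\int_0^\infty e^{i\nu r}F(r,k)\,dr .$$

Write $F=\sum_\mu F_\mu$ over $\mu=1,2,4,\dots$, using successive differences of $\prod_i\chi(k_i/\mu)$. By telescoping the product, each shell splits into at most three terms. In each term all momenta are $O(\mu)$ and a specified line, say the third, has $\omega_3\ge c\mu$. The shells have three properties.

**(a)** The total mass of a shell is $O(1)$, and $|F_\mu(0,k)-F_\mu(0,0)|\le C|k|/\mu$. To see this, route $k$ through the third line. Its weight is $O(\mu^{-2})$ with gradient $O(\mu^{-3})$, and the other two integrals give $O(\mu^2)$. Shifting a face of the cube changes the integral by the same order.

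**(b)** The density of $\Omega$ in a shell is at most $C\mu^{-1/2}$. At fixed $k_1$, (A.1) gives $C\ln(2\mu)/(\mu|k-k_1|)$. Integrating against $\omega_1^{-2}d^3k_1$ adds one more logarithm.

**(c)** For $\mu\le M$, $F_\mu$ obeys (A.2). Here we use that $(1-e^{-\hbar\Omega})/\hbar\Omega=\int_0^1e^{-s\hbar\Omega}ds$ is an average of products over the lines.

By (b), for all real $\nu$,

$$\Big|\int_0^se^{i\nu r}F_\mu\,dr\Big|\le C\mu^{-1/2}\ln(2+\mu s).$$

For $\mu\le M$, (c) improves this to $C\mu^{-1/2}\ln2\mu$, uniformly in $s$.

Put $F^M=\sum_{\mu\le M}F_\mu$ and $r_*=M^{C_1}$, with $C_1$ large enough that the integral of (A.2) beyond $r_*$ is $O(M^{-2})$. Define

$$\zeta_k=-\frac{F^M(0,k)+\sum_{\mu>M}F_\mu(0,0)}{2\omega_k}-\frac i2\int_0^{r_*}e^{i\omega_kr}F^M(r,k)\,dr .$$

Its derivatives of any fixed order are $O(M^C)$ for $|k|\le2M$. The preceding bounds give

$$\zeta_k=-\frac{F(0,0)}{2\omega_k}+O(1),\qquad0\le F(0,0)\le C\ell .\tag{A.3}$$

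They also give, for $r_*\le s\le\varepsilon^{-2}$,

$$-\frac{F(0,k)}{2\omega_k}-\frac i2\int_0^se^{i\omega_kr}F(r,k)\,dr=\zeta_k+O(\ell M^{-1/2}).\tag{A.4}$$

The same bounds apply if the upper limit $s$ is replaced by the exponential regulator in (3), whose rate is of order $\varepsilon^3$. This proves (7).

As $\hbar\to0$, $g_\pm\to1/2\omega^2$. By dominated convergence over the shells, $\Gamma_p/\varepsilon^2$ tends to $\pi$ times the limiting density of $\Omega$ at $\omega_p$, uniformly for $|p|\le p_*$. Only the three sign patterns with one minus sign are kinematically allowed, which gives the first formula in (4). The limit is continuous in $p$. It is positive because forward scattering provides regular points of the resonance surface.

At $p=0$ we have $d^3k_1d^3k_2=8\pi^2\prod_i\omega_i\,d\omega_i$. The triangle inequalities hold whenever $\omega_1=\omega_2+\omega_3-1$. Thus

$$\frac{\Gamma_0}{\varepsilon^2}\to\frac1{128\pi^3}\int_1^\infty\!\!\int_1^\infty\frac{d\omega_2\,d\omega_3}{\omega_2\omega_3(\omega_2+\omega_3-1)}=\frac1{128\pi^3}\cdot\frac{\pi^2}6=\frac1{768\pi}.$$

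## Appendix B. The interacting thermal state

We prove the following expansion.

*Let $X$ be a polynomial in the $a_k,a_k^\dagger$ of degree $O(\ell)$, whose coefficients have absolute sum at most $e^{C\ell^4}$. Then, up to $O(e^{-\ell^4})$, $\langle X\rangle$ equals the sum of its Feynman graphs with at most $\lceil\ell^4\rceil$ Euclidean vertices.*

These graphs have no vacuum components and no self-contractions. All operators in this paper satisfy the hypothesis, and the error is far below every bound we use. The proof is by stochastic quantization [18, 19], which was applied to asymptotic expansions in Ref. [20].

**Euclidean representation.** Let $s\in[0,1]$ be periodic Euclidean time, let $\mathcal D=(\hbar^{-1}\partial_s,\nabla)$, and let $\Pi$ project onto the cube. The free Euclidean field has covariance $(1-\mathcal D^2)^{-1}\Pi$. Put $U=\int_0^1V\,ds$, and let $\mathbb E_u$ be the normalized expectation with weight $e^{-uU}$.

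Apply the Feynman–Kac formula to Weyl operators and differentiate. For linear fields $\Phi_i$ and coupling $u$, this gives

$$\langle{:}\Phi_1\cdots\Phi_r{:}\rangle=\mathbb E_u\big[e^{uU}\partial_{h_1}\cdots\partial_{h_r}e^{-uU}\big],$$

where $h_i(s,x)$ is the free contraction of $\Phi_i$ with $\phi(s,x)$. Hence $\langle X\rangle=\mathbb E_\varepsilon\mathcal F_\varepsilon$. Here $\mathcal F_u$ is a polynomial of degree $O(\ell)$ in $u$ and in integrals of $\phi,\phi^2,\phi^3$ against bounded functions.

The Euclidean measure is invariant [21] under the Langevin equation

$$\partial_\sigma\phi=-(1-\mathcal D^2)\phi-\frac u6\,\Pi{:}\phi^3{:}+\sqrt2\,\Pi(\text{white noise}).$$

We run it for $0\le\sigma\le1/\varepsilon$. Let $Z$ be its stationary solution for $u=0$.

**A good event.** With sup norms over $(\sigma,s,x)$, define

$$|v|=\|v\|_\infty+\|\mathcal Dv\|_\infty,\qquad|f|_*=\inf_{f=f_0+\mathcal D\cdot f_1}\big(\|f_0\|_\infty+\|f_1\|_\infty\big)+\varepsilon^5\|f\|_\infty .$$

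The Leibniz rule gives $|fv|_*\le C|f|_*|v|$.

Let $\mathcal G=(\partial_\sigma+1-\mathcal D^2)^{-1}\Pi$, with zero initial data. Then $|\mathcal Gf|\le\ell^C|f|_*$. This follows from the heat-kernel bounds $\|\mathcal D^je^{\sigma\mathcal D^2}\|_{\infty\to\infty}\le C\sigma^{-j/2}$, using $\|f\|_\infty$ for times below $\varepsilon^{10}$. The projection $\Pi$ costs $C\ln^3(L/\varepsilon)\le\ell^C$.

For $f={:}Z^j{:}$ choose $f_0=(1-\mathcal D^2)^{-1}f$ and $f_1=-\mathcal Df_0$. Their variances are bounded by

$$C\int\delta\Big(\sum_ik_i\Big)\prod_{i=1}^{j+1}\frac{d^3k_i}{\omega_i^2},\qquad|k_i|\le C/\varepsilon .$$

This is $O(1)$, $O(\ell)$ and $O(\ell/\varepsilon)$ for $j=1,2,3$. Gaussian hypercontractivity and Kolmogorov's continuity estimate, on a region of volume $e^{O(\ell^3)}$, now give

$$|Z|_*,\ |{:}Z^2{:}|_*\le\varepsilon^{-1/10},\qquad|{:}Z^3{:}|_*\le\varepsilon^{-3/5},$$

outside an event of probability $e^{-\varepsilon^{-c}}$.

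On the good event, for complex $|u|\le\varepsilon^{2/3}$, the map

$$v\mapsto-\frac u6\,\mathcal G\big[{:}Z^3{:}+3{:}Z^2{:}\,v+3Zv^2+v^3\big]$$

is a contraction of the ball $|v|\le1$. Its fixed point gives a solution $\phi_u=Z+v$ of the Langevin equation that is analytic in $u$.

**Comparison with equilibrium.** Set $u=\varepsilon$. Let $\phi_\varepsilon+y$ be a stationary solution driven by the same noise. Then

$$\frac12\partial_\sigma\int y^2=-\int\big(y^2+|\mathcal Dy|^2\big)-\frac\varepsilon6\int\big(3{:}\phi_\varepsilon^2{:}\,y^2+3\phi_\varepsilon y^3+y^4\big).$$

Put $I=\int(y^2+|\mathcal Dy|^2)$. Integration by parts gives

$$\Big|\int{:}\phi_\varepsilon^2{:}\,y^2\Big|\le C\varepsilon^{-1/10}I,\qquad3\Big|\int\phi_\varepsilon y^3\Big|\le\int y^4+C\varepsilon^{-1/5}I .$$

Therefore $\partial_\sigma\int y^2\le-\int y^2$, however large $y$ is. This takes the place of convexity of the potential.

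By Jensen's inequality the normalization of $e^{-\varepsilon U}$ is at least one. Also $U\ge\frac1{48}\int\phi^4-CL^3\varepsilon^{-2}$. Hence the stationary moments of $\int\phi^4$ of order $O(\ell)$ are at most $e^{\ell^C}$. These moments control both the bad event and the local Lipschitz constant of $\mathcal F_\varepsilon$ in $L^2$. It follows that at $\sigma=1/\varepsilon$

$$\langle X\rangle=\mathbb E\big[1_{\rm good}\,\mathcal F_\varepsilon(\phi_\varepsilon)\big]+O(e^{-\varepsilon^{-c}}).$$

**Expansion.** The function $\mathbb E[1_{\rm good}\mathcal F_u(\phi_u)]$ is analytic and bounded by $e^{C\ell^4}$ for $|u|\le\varepsilon^{2/3}$. By Cauchy's estimate, its Taylor remainder at $u=\varepsilon$ after order $\lceil\ell^4\rceil$ is at most $e^{C\ell^4}\varepsilon^{\ell^4/3}\le e^{-\ell^4}$.

Each retained coefficient is the expectation of a polynomial in $Z$ whose $L^2$ norm is at most $e^{\ell^C}$. Removing the indicator, and starting the Langevin time at $-\infty$, therefore change it by $O(e^{-\varepsilon^{-c}})$. The resulting stationary tree expansion equals the Feynman expansion order by order [18]. This proves the claim.

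## Appendix C. Bounds on graphs

### C.1 The graphs and their majorant

We allow a larger class of operators $X$ than words, still of order at most $2\ell$ and with the weight defined as before:

- A last window of size $\delta_2$ may contain $D_j$ instead of $Y_j$.
- In such a window, $\zeta$ and $\bar\zeta$ may be multiplied by a complex number $\theta$ with $|\theta|\le1/\ell\delta_2$.
- Lines and vertices may carry bounded multipliers.
- One further $K$ or $K'$ may be applied at the end.

By Appendix B, $\langle X'^\dagger X\rangle$ and $\langle XX'^\dagger\rangle$ are sums of graphs with two external points. A graph has $n$ *timed* vertices from the windows, $n_f\le2$ *final* vertices from the last $K$ or $K'$, and $j$ *static* (Euclidean) vertices. Each vertex is quartic and carries a factor $\varepsilon$.

There are no self-contractions, and by parity the graphs are connected. Including frequency signs, their number is at most $\ell^{C(n+j+1)}$. The vertices of $X$ and of $X'$, each with its external point, form the two *sides*.

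A commutator with $r$ contractions gives $(\prod g_{\sigma_i}-\prod g_{-\sigma_i})/\hbar$. By (6), this telescopes into $r$ terms, each having exactly one line of weight $1/2\omega$. Call that line *retarded*. The retarded lines form two trees, one spanning each side. All other lines have weight $O(\omega^{-2})$. We say that every line has a *first factor* $1/\omega$, and that every non-retarded line also has a *second factor* $1/\omega$.

Let $v$ be a timed vertex in a window of size $\delta_v$, and measure its time $t_v$ from an end of that window. It enters through $e^{i(\Theta_v+z_v)t_v}$. Here $\Theta_v$ is a signed sum of the four frequencies at $v$. By (A.3), $|z_v|\le C\ell\varepsilon^2/\delta_v$ and $|\operatorname{Im}z_v|\le C\varepsilon^2/\delta_v$. The remaining damping factors are bounded by a constant per line.

The time ordering consists of at most $n$ step functions on bounded intervals. Smooth them on the scale $e^{-\ell^6}$, which causes a negligible error, and expand them in Fourier integrals. Each costs $\ell^C$, and the time integrals then factorize. The shifts $z_v$ cost another $C\ell$ each. The graph is therefore bounded by

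$$\ell^{C(n+j+1)}\varepsilon^{n+n_f+j}\sup_{\beta_v\in\mathbb R}\int\prod_{\rm lines}(\text{factors }1/\omega)\prod_{v\ \rm timed}\Xi_v\min\Big(\frac{\delta_v}{\varepsilon^2},\frac1{|\Theta_v+\beta_v|}\Big).\tag{C.1}$$

Put $f(x)=\min(\varepsilon^{-2},1/|x|)$. Both $f$ and the line factors vary by a bounded ratio over a cell of the momentum lattice, so sums may be bounded by integrals. By (A.1), for a ball of radius $R$ and momenta $O(1/\varepsilon)$,

$$\int_{\rm ball}d^3k\,\frac{f(\pm\omega_k\pm\omega_{k+a}+\beta)}{\omega_k\,\omega_{k+a}}\le\frac{C\ell R}{|a|}.\tag{C.2}$$

This bound does not deteriorate near the light cone.

### C.2 The general bound

**Counting loops.** Call the subgraph formed by the static and final vertices the *base*. Add the timed vertices to it one at a time, smaller $\delta_v$ first, and on each side in reverse order of application.

Every timed vertex has a line to a vertex added later or to an external point. It therefore has at most three *down-lines* to the graph already built, and it closes $d_v\in\{0,1,2\}$ new loops. Let $n_d$ be the number of timed vertices with $d_v=d$.

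At each stage consider the sum, over components, of $\frac12(\text{number of outgoing lines})-1$. This sum is nonnegative, changes by $1-d_v$ when $v$ is added, and ends at zero. Let $\kappa$ be its value for the base. Then $n_2=n_0+\kappa$ at the end, and $n_2\le n_0+\kappa$ at every stage. In particular $n=2n_0+n_1+\kappa$.

The $i$th vertex with $d=0$ thus precedes the $(i+\kappa)$th vertex with $d=2$, and its size is no larger. Hence

$$\prod_{d_v=0}\delta_v\le\operatorname{wt}(X)\operatorname{wt}(X')\,\delta_2^{-(n_1+\kappa)/2}.\tag{C.3}$$

**Integrating one vertex.** Fix a dyadic scale $\mu_e\le\omega_e<2\mu_e$ for each line $e$, at a cost $C\ell$ per line. Throughout the construction keep a spanning forest that maximizes the product of its scales.

Fix the momenta of all lines that are still absent after $v$ is added. Then $\Theta_v$ depends only on these and on $d_v$ free momenta of its down-lines. We may therefore integrate stage by stage, starting with the base, using bounds uniform in the later momenta.

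If $d_v=1$, two down-lines close a cycle in the forest. Let $\mu_1$ be the least scale on this cycle. If $d_v=2$, the three down-lines continue along the forest into three disjoint paths from $v$ to a common vertex. Let $\mu_1\le\mu_2\le\mu_3$ be the least scales on these paths. The maximal forest is updated by *discarding* the line that realizes $\mu_1$, and also the line that realizes $\mu_2$ if $d_v=2$.

The momentum $k_i$ of the corresponding down-line lies in a ball of radius $\ell^C\mu_i$, whose center depends only on the fixed momenta. This is clear if the line of least scale is a down-line. Otherwise remove that line from the previous forest. By maximality, all previously present lines across the resulting cut have scale at most $\mu_i$. Momentum conservation across the cut then confines $k_i$. When $d_v=2$, the sum $Q=k_1+k_2+k_3$ is fixed, so $k_3$ also lies in a ball of radius $\ell^C\mu_2$.

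Using only the first factors of the down-lines, the three cases give the following bounds.

- For $d_v=0$ we get $\delta_v/\varepsilon^2$.
- For $d_v=1$ we get $\ell^C\mu_1/q_0$. This is (C.2), in which $a$ is a transfer of $v$.
- For $d_v=2$ we get $\ell^C\mu_1\mu_2$. Apply (C.2) to $k_2$, and then use $\int_{\rm ball}d^3k_1/(\omega_1|Q-k_1|)\le CR$.

Each loop closed by a timed vertex thus costs one power of the scale of its discarded line. Each loop of the base costs three powers.

**Cancelling the scales.** Let $\mathcal B$ be the maximal forest of the base. Its union with the retarded lines has no cycle, because the base contains at most one vertex from each side. Extend this union to a spanning tree $\mathcal T$. By maximality of the final forest,

$$\prod_{e\ \rm discarded}\mu_e\le\prod_{e\notin\mathcal T}\mu_e .\tag{C.4}$$

The lines outside $\mathcal T$ are not retarded, so their second factors cancel the right side.

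The first factors of all base lines are still unused, as are the second factors of the lines in $\mathcal B$. What remains is therefore at most

$$\prod_{e\in{\rm base}\setminus\mathcal B}\mu_e\ \prod_{e\in\mathcal B}\mu_e^{-2}\le1.\tag{C.5}$$

To prove (C.5), keep only the base lines above a given scale. A component with $r\ge2$ vertices has at most $2r-1$ lines, since at least two of its legs are not among them. Exactly $r-1$ of these lines lie in $\mathcal B$. At most $r\le2(r-1)$ lie outside it. Multiplying over all dyadic thresholds gives the inequality.

Collecting the powers of $\varepsilon$ and using (C.3), each graph is bounded by

$$\ell^{C(n+j+1)}\operatorname{wt}(X)\operatorname{wt}(X')\;\varepsilon^{n_f+j}\,\big(\varepsilon\delta_2^{-1/2}\big)^{\kappa}\big(\varepsilon^{1/4}\delta_2^{-1/2}\big)^{n_1}.\tag{C.6}$$

Summing over graphs and over $j$ proves Estimate 1. The graphs with static vertices together gain a factor $\varepsilon\ell^C$.

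If all vertices are timed and all $\delta_v$ are replaced by one, the argument applies to any connected graph whose retarded lines form a forest. One then adds the vertices in order of decreasing distance from the external points.

### C.3 Three improvements

**(a) A hard line between the sides.** Suppose the base is empty. Then $\mathcal T$ consists of the two retarded trees and one line of our choice joining the sides. The second factor of that line is unused. If some line between the sides has momentum at least $M/3$, we gain $C/M$.

**(b) Graphs that do not reduce to a line.** Suppose again that the base is empty. If two vertices are joined by three lines, *reduce* the graph by deleting them and merging their two outer lines. We claim that if repeated reduction leads to a graph with vertices but no triple line, then the original graph is at most

$$\ell^{C(n+1)}\varepsilon^{1/4}.\tag{C.7}$$

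A triple line contains at most one retarded line. In (C.1), bound the factor of one of its vertices by $\varepsilon^{-2}$, which cancels the two couplings. For the other vertex, (A.1) gives

$$\int d^3k_1d^3k_2\,\frac{f(\Theta+\beta)}{\omega_1\omega_2^2\omega_3^2}\le\ell^C .$$

The merged line has weight $O(\omega^{-2})$. Each reduction therefore costs $\ell^C$ and leaves a majorant of the same form. If it creates a self-contraction, the graph vanishes because of $\Xi$.

Consider the graph that is left. If $n_1\ge1$, the bound of C.2 already gives (C.7). Otherwise $n_2=n_0\ge1$. Let $v$ be the first vertex with $d_v=2$, so that the graph preceding it is a forest.

Since there is no triple line, one of the three paths from $v$ passes through an intermediate vertex $x$. Let $k$ be the momentum of the down-line on this path. Exactly two legs of $x$ depend on the loop momenta of $v$, and

$$\Theta_x=\pm\omega_{k+a'}\pm\omega_{k+a'+a}+{\rm const},\qquad|a|\ge q_0 .$$

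In C.2 we bounded $f(\Theta_x+\beta_x)$ by $\varepsilon^{-2}$. We now keep it, together with the first factors of these two legs, which are not needed elsewhere.

Integrate first over the other down-line with the smaller ball, using (C.2). Then split the $k$ integral at $|Q-k|=\varepsilon^{1/2}$:

$$\int_{\rm ball}\frac{d^3k\;f(\Theta_x+\beta_x)}{|Q-k|\,\omega_{k+a'}\,\omega_{k+a'+a}}\le C\varepsilon^{-1}+\frac{C\ell R}{\varepsilon^{1/2}q_0}\le C\ell R\,\varepsilon^{-2}\,\varepsilon^{3/4}.$$

The product of the two radii is still at most $\ell^C\mu_1\mu_2$. We have gained $\varepsilon^{3/4}$, which proves (C.7).

**(c) Small transfers.** We claim that for $X$ of order $n$ without a final vertex,

$$\|K'X\|\le\ell^{C(n+1)}\operatorname{wt}(X)\,\varepsilon^{21/10}.\tag{C.8}$$

At each of the two final vertices we may assume that one specified transfer is at most $2q_0$. Graphs with $j\ge3$ already carry $\varepsilon^5$, so let $j\le2$.

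Suppose that the transfer at a final vertex is independent of all loop momenta. Splitting that vertex into two bivalent halves then disconnects the graph. By parity, one part has no external point. It consists of static vertices, and of at least two because there are no self-contractions. Since $j\le2$, this cannot happen at both final vertices.

Hence one of the two transfers, $q$, depends on a loop momentum. Consider the first stage at which it does. If this stage is the base, the restriction on $q$ gains $q_0^3=\varepsilon^{9/4}$.

Otherwise $\kappa+j\ge1$. Indeed, $\kappa=j=0$ would mean that the final vertices are joined by a triple line, and all their transfers would then depend on base loops. At the stage in question, $q$ is a constant plus or minus the sum of a proper subset of the down-line momenta entering one component. Thus $q=\pm k_i+{\rm const}$ for some $i$, and $k_i$ lies in a ball of radius $2q_0$.

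- If $d_v=2$, integrating $k_i$ last gains $q_0^2=\varepsilon^{3/2}$.
- If $d_v=1$, bound the integral by $C\varepsilon^{-2}q_0^3$. This replaces one factor $\varepsilon^{1/4}$ in (C.6) by $\varepsilon^{5/4}$.

In every case the total power is at most $\varepsilon^{17/4}/\delta_2\le\varepsilon^{21/5}$, which proves (C.8).

## Appendix D. Proofs of Estimates 2 and 3

### D.1 A short window

With $N=\lfloor\ell\rfloor$, Duhamel's formula reads

$$\alpha_hP=\sum_{j\le N}D_j(h)P+\int_0^hds\;\alpha_{h-s}\Big(KD_N(s)P+K'\sum_{j\le N}D_j(s)P\Big).$$

The restriction $n\le2\ell^{2/5}$ ensures that $\ell^{Cn}$ is smaller than any power of $M$. By stationarity, (C.6) and (C.8), the integral is $O(\varepsilon^{1/20})$. By (C.6), the terms with $j\ge3$ sum to at most $\ell^{C(n+1)}\operatorname{wt}(P)\delta_2^{3/2}$.

It remains to treat $D_1P$ and $D_2P$. The graphs of $P$ are trees, whose uncontracted legs we call *leaves*. Let $x$ be the first new vertex and $y$ the second. The new graphs fall into three classes.

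**Trees.** Here each new vertex has exactly one contraction. The part with the cutoffs $\chi(k/M)$ on all new legs is $Y_j^0(h)P$. The superscript denotes the value of the parameter $\theta$ of C.1.

In the complementary part, some leaf has momentum at least $M/3$. By C.3(a) and the gain from static vertices, this part has norm at most $\ell^{C(n+1)}M^{-1/2}$.

**Self-energy insertions.** Here $x$ and $y$ are joined by a triple line, and the fourth leg of $y$ is uncontracted. These graphs act on one leaf at a time. Evaluating the two commutators gives $a_k\mapsto e^{-i\omega_kh}u_ka_k+v_ka_{-k}^\dagger$, with

$$u_k=-\frac{i\varepsilon^2}{2\omega_k}\int_0^h(h-r)e^{i\omega_kr}\partial_rF\,dr,\qquad v_k=-\frac{i\varepsilon^2}{2\omega_k^2}\int_0^h\sin[\omega_k(h-r)]\,\partial_rF\,dr .$$

Strictly, $F$ here contains $\Xi^2$ and momentum sums. Replacing the sums by integrals costs $\varepsilon^{-C}/L$. By (A.1), the region removed by $\Xi$ has mass and $\Omega$-density $O(\ell q_0^2)$. After integration by parts, both changes are negligible.

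Integration by parts and (A.4) give

$$u_k=-i\varepsilon^2h\,\zeta_k+O(\ell M^{-1/2}),\qquad v_k=O(\varepsilon^2\ell).$$

By (C.6), this class equals $\partial_\theta Y_0^\theta(h)P|_{\theta=0}$ up to $\ell^{C(n+1)}M^{-1/2}$.

**All other graphs.** These contain a cycle. We show that their sum has squared norm $O(\varepsilon^{1/5})$. By (C.6), only graphs without static vertices need attention.

Suppose first that a new vertex, at time $t'$, is joined by a triple line to a vertex $v$ of $P$. The three lines are leaves of $P$, so they carry cutoffs $\chi(k/M)$ and smooth damping factors. By (A.2), their loop integral is at most $M^C(1+t_v-t')^{-3/2}$. The error from the momentum sums is again negligible.

With these two times fixed, the reduced graph is at most $\ell^{C(n+1)}$. The two times lie in different windows, $0\le t'\le h\le t_v$. Their integration therefore gives

$$\varepsilon^2M^C\int_0^hdt'\int_h^\infty\frac{dt_v}{(1+t_v-t')^{3/2}}\le C\varepsilon M^C .$$

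Suppose next that there is no such triple line. The only possible triple line on this side then joins $x$ and $y$, and in that case the fourth leg of $y$ is contracted with $P$. Reduce it if it is present. The side now has a cycle and no triple line.

No further reduction can destroy this cycle or create a line within this side. This is because each side stays connected to its own external point. A reduction within the other side therefore cannot join two vertices of ours, and a reduction between the sides only removes a pendant vertex from each. The full graph does not reduce to a line, so (C.7) applies.

**Conclusion.** The operator $Y_j^\theta(h)P$ is analytic in $\theta$. For $|\theta|\le1/\ell\delta_2$ and $j\le2$, its norm is at most $\ell^{C(n+1)}\operatorname{wt}(P)\delta_2^{j/2}$. Cauchy's estimate then gives

$$\Big\|W_2(h)P-\big(Y_0^0+\partial_\theta Y_0^\theta|_{\theta=0}+Y_1^0+Y_2^0\big)P\Big\|\le\ell^{C(n+1)}\operatorname{wt}(P)\,\delta_2^{3/2}.$$

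The expression in parentheses is what remained of $D_0+D_1+D_2$. This proves Estimate 2.

### D.2 A bound without logarithms

Let $X=Y_{j'}(t')Y_j(t)P_0$ have order $n$. It is a sum over rooted ternary trees with frequency signs and assignments of vertices to windows. There are at most $C_0C^{j+j'}$ of these.

Combine all orders of application compatible with a given tree into one time integral. Its domain $\Delta$ lies in the product of the windows, so $\varepsilon^{2n}|\Delta|\le\delta_0^n$.

In $\|X\|^2$, the graphs with static vertices and the graphs that do not reduce to a line contribute at most $\ell^{C(n+1)}\varepsilon^{1/4}\le\varepsilon^{1/5}$. Any other graph pairs the leaves of two trees and reduces to a line. Each reduction removes a vertex with three leaves from each tree. By induction, the pairing comes from an isomorphism of rooted trees, so there are at most $6^n$ such pairings for two given trees.

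By the Cauchy–Schwarz inequality, it now suffices to bound the squared $L^2$ norm of the amplitude of one tree. Up to a factor $C_0C^{j+j'}$, this is

$$\varepsilon^{2n}\int\prod_v\frac{d^3k_{v1}\,d^3k_{v2}}{(\omega_{v1}\omega_{v2}\omega_{v3})^2}\,\Big|\int_\Delta dt\;e^{i\sum_v(\tilde\Theta_v+\tilde z_v)t_v}\Big|^2,\tag{D.1}$$

where $k_{vi}$ are the three legs created at $v$. The constant $C$ is independent of $P_0$, because only lines of $P_0$ cross the earlier windows.

In $\tilde\Theta_v$ we use the frequencies $\tilde\omega_k=[\omega_k^2-\varepsilon^2F(0,0)]^{1/2}$. This absorbs the logarithmic term of (A.3) into the mass and leaves $|\tilde z_v|\le C\varepsilon^2$.

Given the momentum entering $v$, the variable $\tilde\Theta_v$ has density at most $C$. This is property (b) of Appendix A, summed over the shells, and it is unaffected by the small change of mass. Integrating from the leaves to the root shows that the joint density of all the $\tilde\Theta_v$ is at most $C^n$.

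Expand $\exp(i\sum\tilde z_vt_v)$ in a power series. Each term is a bounded function of the momenta times a function of the times. Apply Plancherel's theorem in $\mathbb R^n$ to each term and sum the norms. This bounds (D.1) by

$$C^n\varepsilon^{2n}|\Delta|\le(C\delta_0)^n .$$

Replacing the momentum sums by integrals costs $\varepsilon^{-Cn}/L$, which is negligible by (2). Hence

$$\|X\|^2\le C_0(C\delta_0)^{j+j'}+\varepsilon^{1/5}.$$

Choosing $\delta_0=1/4C$ proves Estimate 3.
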